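\documentclass[11pt]{article}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\supp}{\operatorname{supp}}

\title{Linear growth of Reeb chords in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
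By a theorem of Hutchings and Taubes (\cite{HT}), every Legendrian knot in a closed contact three-manifold has a Reeb chord. We show that for every contact form and every Legendrian link, the number $n(T)$ of chords of length at most $T$ satisfies $\limsup n(T)/T>0$, and exceeds $T^{1-\varepsilon}$ for all large $T$. The linear rate is optimal, and no genericity is assumed. The proof uses neither holomorphic curves nor gauge theory, and includes a new proof of the existence of a chord. It rests on the observation that the helicity of Legendrian currents is negative definite up to an error which is compact relative to the Reeb derivative.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper determines the slowest possible growth rate of Reeb chords on a closed contact $3$-manifold.

\subsection{From one chord to many}

Let $Y$ be a closed $3$-manifold with a smooth contact form $\alpha$, Reeb vector field $R$ and Reeb flow $\varphi_t$. Let $\Lambda\subseteq Y$ be a non-empty Legendrian link. A {\bf Reeb chord} of {\bf length} $t>0$ is a pair $(q,t)$ such that both $q$ and $\varphi_t(q)$ lie on $\Lambda$. We write $n(T)\in\ZZ_{\geq0}\cup\{\infty\}$ for the number of chords of length at most $T$.

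Arnold's chord conjecture (\cite{Arnold}) predicts that a chord exists. It was proved by Mohnke \cite{Mohnke} for boundaries of subcritical Stein manifolds, and by Hutchings and Taubes \cite{HT} for all closed $3$-manifolds, using embedded contact homology and Seiberg--Witten theory. See \cite{Shelukhin} for recent work on existence and on the length of the shortest chord. As for multiplicity, Colin, Hryniewicz and Rechtman \cite{CHR} use Birkhoff sections to show that, for a $C^\infty$-generic contact form, every Legendrian knot has infinitely many geometrically distinct chords. Growth estimates are usually derived from a large Floer homology or from hyperbolicity of the flow, and neither is available in general.

\begin{question}\label{question}
How fast must $n(T)$ grow, for an arbitrary triple $(Y,\alpha,\Lambda)$?
\end{question}

The following example shows that nothing better than linear growth can be expected.

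\begin{example}\label{example}
Let $Y=\{\pi|z_1|^2/a+\pi|z_2|^2/b=1\}\subseteq\CC^2$ carry the standard contact form, with $a/b$ irrational, and let $\Lambda=Y\cap\RR^2$. The flow is $(e^{2\pi it/a}z_1,e^{2\pi it/b}z_2)$. Every chord starts at one of the four points of $\Lambda$ on the coordinate axes, and
\[n(T)=2\lfloor 2T/a\rfloor+2\lfloor 2T/b\rfloor.\]
\end{example}

Our main result answers Question \ref{question}: this rate is the smallest one.

\begin{theorem}\label{thm:main}
Let $\Lambda$ be a non-empty Legendrian link in a closed $3$-manifold with any contact form. Then
\[\limsup_{T\to\infty}\frac{n(T)}{T}>0.\]
Moreover, for every $\varepsilon>0$ we have $n(T)>T^{1-\varepsilon}$ for all sufficiently large $T$.
\end{theorem}

\subsection{From chords to helicity}

There is nothing to prove if $n(T)=\infty$ for some $T$. Otherwise all chords are isolated. After orienting $\Lambda$, each chord $c$ then has an index $\ind(c)\in\{-1,0,1\}$ (Definition \ref{def:measure}), and we can cancel chords of equal length against each other:
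\[\nu(T):=\sum_{0<\ell\leq T}\Big|\sum_{c\text{ of length }\ell}\ind(c)\Big|\leq n(T).\]
Theorem \ref{thm:main} is a consequence of the following sharper statement.

\begin{theorem}[Propositions \ref{prop:nonzero}+\ref{prop:linear}+\ref{prop:allscales}]\label{thm:signed}
Suppose $n(T)<\infty$ for all $T$. Then both conclusions of Theorem \ref{thm:main} hold with $\nu$ in place of $n$.
\end{theorem}

Let us describe the proof. The signed count of chords records the jumps of the linking number of $\Lambda$ with $\varphi_t(\Lambda)$. On weighted averages of the curves $\varphi_t(\Lambda)$, linking becomes the {\bf helicity} pairing $B(x,y)=\int x\wedge d\bar y$ of their primitives, as in \cite{Hopf}. On general $1$-forms, $B$ is an indefinite form of order one. The Legendrian condition $\alpha\wedge dx=0$ removes its leading part, and what remains is $-\|x\|_{L^2}^2$ plus a term which is compact relative to $L_R$ (Lemma \ref{lem:key}). Hence the flow has discrete spectrum on any invariant subspace where $B\geq0$.

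This is used in two ways. If all signed counts vanished, the averages of $\Lambda$ would span such a subspace. Some exponentially decaying weight would then average the curves $\varphi_t(\Lambda)$ to the zero current, which is impossible when chords are isolated. If the signed counts were non-zero but of sublinear growth, their Fourier transform would have a sign away from a discrete set and no mass on that set. This would make $B$ semi-definite, which is incompatible with the absence of very short chords.

Dang and Rivi\`ere \cite{DR} expressed Poincar\'e series of geodesic arcs on negatively curved surfaces through Legendrian currents and the resolvent of the flow, and related them to linking numbers. We use the same kind of expression, but the continuation of the resolvent comes from $B$ instead of hyperbolicity. Our treatment of the spectrum is modelled on operator theory in indefinite inner product spaces, in particular on the spectral points of type $\pi_\pm$ of \cite{AJT}; the statements we need are proved directly.

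\medskip\noindent
{\bf Structure of the paper:} Section \ref{section:helicity} proves the basic estimate for the helicity of Legendrian currents. Section \ref{section:chords} computes the helicity of the averages of $\Lambda$ in terms of chords. Section \ref{section:proof} combines the two to prove Theorem \ref{thm:signed}.

\medskip\noindent
{\bf Convention:} Forms and test functions are complex valued, $\|\cdot\|$ is the $L^2$ norm, and $\hat g(\tau)=\int g(t)e^{-i\tau t}dt$. Currents are regarded as forms with distributional coefficients. The letter $C$ denotes constants which may change from line to line.

\section{Helicity of Legendrian currents}\label{section:helicity}

\subsection{The Hilbert space $\cH$}

Orient $Y$ by $\alpha\wedge d\alpha$. Fix a metric with this volume form for which $R$ is a unit vector orthogonal to $\ker\alpha$, and fix $h>0$ with $|d\varphi_t|\leq e^{h|t|}$. Any $1$-form $x$ splits orthogonally as
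\[x=x(R)\,\alpha+x^\perp,\qquad x^\perp(R)=0,\]
and this splitting commutes with $L_R$. Let $P$ be the Hodge projection onto coexact $1$-forms. It is a pseudodifferential operator of order zero which annihilates closed forms.

\begin{definition}
Let $\cH$ be the Hilbert space of $L^2$ $1$-forms $x$ with $Px=x$ and $\alpha\wedge dx=0$. For $x\in\cH$, put $U_tx:=P(\varphi_t)_*x$.
\end{definition}

The flow preserves $\alpha$, the volume form and the space of closed forms. So $U_t$ is a strongly continuous group on $\cH$, with $\|U_t\|\leq e^{h|t|}$ and $dU_tx=(\varphi_t)_*dx$. Let $A$ be its generator and give the domain $D(A)$ the graph norm $\|\cdot\|_A$. For $x\in D(A)$ we have $Ax=-PL_Rx$ in the sense of distributions, and therefore $L_Rx=-Ax+[L_R,P]x$. The commutator has order zero, because $L_R$ has scalar principal symbol. Thus
\begin{equation}\label{eq:LR}
\|L_Rx\|\leq C\|x\|_A.
\end{equation}

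We will use the standard fact that a dense subspace which is invariant under a strongly continuous group and contained in the domain of its generator is a {\bf core}, that is, dense in the graph norm (\cite[Proposition II.1.7]{EN}).

\subsection{The form $B$}

For $x\in D(A)$ and $y\in\cH$, define
\begin{equation}\label{eq:B}
B(x,y):=-\int_Y x(R)\,\overline{y(R)}\;\alpha\wedge d\alpha+\int_Y\alpha\wedge L_Rx^\perp\wedge\overline{y^\perp}.
\end{equation}
By (\ref{eq:LR}),
\begin{equation}\label{eq:bounded}
|B(x,y)|\leq C\|x\|_A\|y\|.
\end{equation}

\begin{lemma}\label{lem:helicity}
If $x,y\in\cH$ are smooth, then $B(x,y)=\int_Yx\wedge d\bar y$.
\end{lemma}

\begin{proof}
The condition $\alpha\wedge dx=0$ reads $\alpha\wedge dx^\perp=-x(R)\,\alpha\wedge d\alpha$, while $i_Rdx^\perp=L_Rx^\perp$. Together these give
\begin{equation}\label{eq:curl}
dx^\perp=-x(R)\,d\alpha+\alpha\wedge L_Rx^\perp.
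\end{equation}
Since $\alpha\wedge d\bar y=0$, Stokes' theorem gives $\int x\wedge d\bar y=\int x^\perp\wedge d\bar y=\int dx^\perp\wedge\bar y$. Now substitute (\ref{eq:curl}) and use $d\alpha\wedge\overline{y^\perp}=0$.
\end{proof}

\begin{lemma}[{\bf Negativity of helicity}]\label{lem:key}
For $x\in D(A)$,
\begin{equation}\label{eq:key}
\|x^\perp\|_{H^1}\leq C\|x\|_A,\qquad \|x\|^2+\re B(x,x)\leq C\|x\|_A\|x^\perp\|.
\end{equation}
For every $j\geq1$ there is a closed subspace of $D(A)$ of codimension less than $j$ on which
\begin{equation}\label{eq:weyl}
\|x\|^2+\re B(x,x)\leq Cj^{-1/3}\|x\|_A^2,
\end{equation}
with $C$ independent of $j$.
\end{lemma}

\begin{proof}
Equation (\ref{eq:curl}) holds for $x\in D(A)$ in the sense of distributions. Since $d^*x=0$ and $R$ is divergence free, we also have $d^*x^\perp=R(x(R))=(L_Rx)(R)$. The first inequality follows from (\ref{eq:LR}) and the ellipticity of $d+d^*$. The second follows from (\ref{eq:LR}), (\ref{eq:B}) and $\|x\|^2=\|x(R)\|^2+\|x^\perp\|^2$.

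For (\ref{eq:weyl}), require $x^\perp$ to be orthogonal to the first $j-1$ eigenforms of the Laplacian on $1$-forms. Weyl's law in dimension three then gives $\|x^\perp\|\leq Cj^{-1/3}\|x^\perp\|_{H^1}$.
\end{proof}

In particular, by Rellich's theorem, $x\mapsto x^\perp$ is a compact map from $D(A)$ to $L^2$.

\section{The chord measure $\mu$}\label{section:chords}

For the rest of the paper, $\Lambda$ is oriented and $n(T)<\infty$ for all $T$.

\subsection{Indices of chords}

In this section we also allow chords $(q,t)$ with $t<0$; these are the reverses of the usual ones. Given a chord $c=(q,t)$, project the germs of $\varphi_t(\Lambda)$ and $\Lambda$ at $\varphi_t(q)$ along the flow to a small transverse disk, oriented by $d\alpha$. Since $c$ is isolated, we obtain two embedded arcs with an isolated intersection point.

\begin{definition}\label{def:measure}
The {\bf index} $\ind(c)\in\{-1,0,1\}$ is the local intersection number of these two arcs, in this order. The {\bf chord measure} is the signed measure
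\[\mu:=\sum_{c=(q,t),\ t\neq0}\ind(c)\,\delta_t\]
on $\RR$.
\end{definition}

Reversing a chord changes the sign of its index. So $\mu$ is odd, has integer masses, vanishes near $0$, and satisfies $|\mu|([-T,T])=2\nu(T)$.

Each component of $\Lambda$ has a neighborhood with coordinates $(\theta,p,z)\in S^1\times\RR^2$ in which $\alpha=dz-p\,d\theta$ and the component is $\{p=z=0\}$, oriented by $\theta$. To see this, take an annulus through the component transverse to $R$, with coordinates in which $d\alpha=d\theta\wedge dp$ and the component is $\{p=0\}$. On the annulus $\alpha+p\,d\theta=df$ for a function $f$ vanishing on the component, and we let $z$ be the flow time plus $f$. In these coordinates $R=\partial_z$, and a Legendrian arc which is a graph over $\theta$ is the $1$-jet of a function.

\subsection{Averages of $\Lambda$}

For an oriented link $\Gamma$, let $\delta_\Gamma$ be the closed $2$-form with $\int\eta\wedge\delta_\Gamma=\int_\Gamma\eta$ for all $1$-forms $\eta$. If $\Gamma$ is Legendrian, then $\alpha\wedge\delta_\Gamma=0$. For $g\in C_c^\infty(\RR)$, put
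\[\beta_g:=\int g'(t)\,\delta_{\varphi_t(\Lambda)}\,dt.\]
This current is exact, since $\int g'=0$. The map $(q,t)\mapsto\varphi_t(q)$ is an immersion of $\Lambda\times\RR$, so the trace theorem gives $\beta_g\in H^{-3/4}$, depending continuously on $g$. Let $\gamma_g\in\cH$ be the coexact primitive of $\beta_g$. Then
\[U_t\gamma_g=\gamma_{g(\cdot-t)},\qquad \gamma_g\in D(A),\qquad A\gamma_g=-\gamma_{g'}.\]

\begin{prop}\label{prop:formula}
For $f,g\in C_c^\infty(\RR)$,
\[B(\gamma_g,\gamma_f)=\iint g(s)\,\overline{f'(s+t)}\,ds\,d\mu(t).\]
\end{prop}

\begin{proof}
We first smooth $\delta_\Lambda$ among Legendrian currents. Choose contact vector fields $X_1,\dots,X_d$ which span every tangent space. For $a\in\RR^d$ let $\psi_a$ be the time-one map of $\sum a_iX_i$, and put $\Lambda^a=\psi_a(\Lambda)$. Let $\rho_\epsilon$ be a smooth probability density on the $\epsilon$-ball of $\RR^d$. For small $a$ the maps $a\mapsto\psi_a(q)$ are submersions, so
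\[\delta^\epsilon:=\int\rho_\epsilon(a)\,\delta_{\Lambda^a}\,da\]
is a smooth closed form with $\alpha\wedge\delta^\epsilon=0$. Define $\beta_g^\epsilon$ and $\gamma_g^\epsilon$ using $\delta^\epsilon$ in place of $\delta_\Lambda$. The forms $\beta^\epsilon_g$ are bounded in $H^{-3/4}$ and converge weakly to $\beta_g$, hence they converge in $H^{-1}$. Applying this to $g$ and $g'$, we get $\gamma_g^\epsilon\to\gamma_g$ in $D(A)$. By (\ref{eq:bounded}), $B(\gamma_g^\epsilon,\gamma_f^\epsilon)\to B(\gamma_g,\gamma_f)$.

By Cartan's formula, $\int g(s)\,i_R(\varphi_s)_*\delta^\epsilon\,ds$ is another primitive of $\beta_g^\epsilon$. Helicity does not depend on the choice of primitive, so Lemma \ref{lem:helicity} gives
\[B(\gamma_g^\epsilon,\gamma_f^\epsilon)=\int k(t)\Big(\int_Yi_R\delta^\epsilon\wedge(\varphi_t)_*\delta^\epsilon\Big)dt,\qquad k(t):=\int g(s)\overline{f'(s+t)}\,ds.\]
The right hand side is the average over $b$ of $\int_{\RR\times\Lambda^b}k\,\Psi^*\delta^\epsilon$, where $\Psi(t,q)=\varphi_t(q)$. By Sard's theorem and change of variables, it equals
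\[\iint\rho_\epsilon(a)\rho_\epsilon(b)\,I(a,b)\,da\,db,\qquad I(a,b):=\sum_{q\in\Lambda^b,\ \varphi_t(q)\in\Lambda^a}\pm k(t).\]
Here the intersections are transverse for almost every $(a,b)$, and the sign is that of $d\alpha$ on the oriented tangents of $\varphi_t(\Lambda^b)$ and $\Lambda^a$. It remains to show that $I(a,b)\to\int k\,d\mu$ as $(a,b)\to0$ through such values.

For $a=b=0$, the solutions $(q,t)$ with $t\in\supp k$ consist of finitely many chords and possibly of $\Lambda\times\{0\}$. For small $(a,b)$ all solutions are close to these. A transverse chord persists uniquely with the same sign, and gives the expected limit.

Let $c$ be a non-transverse chord of length $\ell$. Near its endpoint, $\Lambda^a$ and $\varphi_\ell(\Lambda^b)$ are the $1$-jets of functions $z_a,z_b$ on a closed interval $J$. Put $F=z_a-z_b$. We choose $J$ so that, for $a=b=0$, the function $F'$ has only one zero, which is interior. The nearby solutions correspond to the critical points of $F$; they have $t=\ell+F$ and sign equal to that of $F''$. Differentiating $\sign(F')\,k(\ell+F)$ shows that their contribution is
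\begin{equation}\label{eq:local}
\frac12\Big[\sign(F')\,k(\ell+F)\Big]_{\partial J}-\frac12\int_Jk'(\ell+F)\,|F'|\,d\theta.
\end{equation}
This expression is continuous in $F\in C^1(J)$ as long as $F'\neq0$ on $\partial J$. For $a=b=0$ it equals $k(\ell)$ times half the jump of $\sign(F')$, which is $\ind(c)k(\ell)$.

Finally, near a component of $\Lambda\times\{0\}$ the contribution is (\ref{eq:local}) with $\ell=0$ and $J=S^1$. There is no boundary term and $F\to0$ in $C^1$, so it tends to zero.
\end{proof}

Let $\cC\subseteq\cH$ be the closure of $\{\gamma_g\,|\,g\in C_c^\infty(\RR)\}$. {\bf From now on $U_t$, $A$ and $B$ are restricted to $\cC$.} The forms $\gamma_g$ are a core for $A$. Since $\mu$ is real and odd, Proposition \ref{prop:formula} shows that $B$ is Hermitian on $D(A)$ and invariant under $U_t$. We use Hermitian symmetry to define $B(x,y)$ whenever one of $x,y$ is in $D(A)$. Differentiating the invariance on the core gives
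\begin{equation}\label{eq:skew}
B(Ax,y)+B(x,Ay)=0,\qquad x,y\in D(A).
\end{equation}
In particular, for $\lambda\in\CC$ and $x\in D(A)$,
\begin{equation}\label{eq:energy}
(\re\lambda)\,B(x,x)=\re B(x,(\lambda-A)x).
\end{equation}

\begin{corollary}\label{cor:positive}
If $\mu\neq0$, then $B(\gamma_g,\gamma_g)>0$ for some $g\in C_c^\infty(\RR)$.
\end{corollary}

\begin{proof}
Otherwise $B$ is semi-definite on the forms $\gamma_g$. Since $\mu$ vanishes near $0$, we have $B(\gamma_g,\gamma_g)=0$ whenever $g$ is supported in a short interval. The Cauchy--Schwarz inequality and a partition of unity give $B(\gamma_g,\gamma_f)=0$ for all $f,g$. Hence the distribution $\mu$ has zero derivative. Being atomic, it is zero.
\end{proof}

\section{Proof of the main results}\label{section:proof}

\subsection{Non-vanishing of the chord measure}

Fix $\lambda_0=h+1$. Recall that the Schatten class $S_q$ consists of the compact operators whose singular values satisfy $\sum s_j^q<\infty$.

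\begin{lemma}\label{lem:schatten}
Let $\cN\subseteq D(A)$ be a linear subspace which is invariant under all $U_t$ and on which $B(x,x)\geq0$. Then the restriction $W$ of $(\lambda_0-A)^{-1}$ to the closure $\overline{\cN}\subseteq\cC$ belongs to $S_7$.
\end{lemma}

\begin{proof}
The subspace $\cN$ is a core for the generator on $\overline{\cN}$, so $B\geq0$ on $D(A)\cap\overline{\cN}$. The operator $W$ maps $\overline{\cN}$ boundedly to this space with the graph norm. By (\ref{eq:weyl}), $\|Wx\|\leq Cj^{-1/6}\|x\|$ on a subspace of codimension less than $j$. Thus $s_j(W)\leq Cj^{-1/6}$.
\end{proof}

We also need Carleman's inequality (\cite[Section XI.9]{DS}): if $W\in S_q$ for a positive integer $q$, then the regularized determinant $\Delta(z)=\det_q(1+zW)$ is entire with $\Delta(0)=1$, the operator $\Delta(z)(1+zW)^{-1}$ extends to an entire function of $z$, and both are bounded in norm by $\exp(C(1+|z|^q))$.

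\begin{prop}\label{prop:nonzero}
The measure $\mu$ is not zero.
\end{prop}

\begin{proof}
Suppose $\mu=0$. By Proposition \ref{prop:formula}, Lemma \ref{lem:schatten} applies to $\cN=\{\gamma_g\}$, so $W=(\lambda_0-A)^{-1}$ is in $S_7$ on all of $\cC$. Note that $(\lambda-A)^{-1}=W(1+(\lambda-\lambda_0)W)^{-1}$. Put
\[\Phi(\lambda):=e^{-\lambda^8}\det\nolimits_7\big(1+(\lambda-\lambda_0)W\big).\]
By Carleman's inequality, $\Phi(\lambda)$ and $\Phi(\lambda)(\lambda-A)^{-1}$ are entire and decay rapidly in the strip $|\re\lambda|\leq\lambda_0$. The function
\[G(t):=\int_{\re\lambda=\sigma}\Phi(\lambda)e^{-\lambda t}\,d\lambda\]
does not depend on $\sigma\in[-\lambda_0,\lambda_0]$. Hence $|G(t)|\leq Ce^{-\lambda_0|t|}$, and $G\not\equiv0$ because $\Phi\not\equiv0$.

The resolvent $(\lambda-A)^{-1}$ equals $\int_0^\infty e^{-\lambda t}U_t\,dt$ on the line $\re\lambda=\lambda_0$, and equals $-\int_{-\infty}^0e^{-\lambda t}U_t\,dt$ on the line $\re\lambda=-\lambda_0$. By Cauchy's theorem the integrals of $\Phi(\lambda)(\lambda-A)^{-1}$ over these two lines agree, which means that
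\[\int_\RR G(t)\,U_tx\,dt=0\qquad\text{for all }x\in\cC.\]
Choose $g$ such that $H:=G*g'$ is not identically zero. Taking $x=\gamma_g$ and applying $d$, we obtain
\begin{equation}\label{eq:zero}
\int_\RR\int_\Lambda H(t)\,\eta(\partial_q\Psi)\,dq\,dt=0,\qquad\Psi(t,q)=\varphi_t(q),
\end{equation}
for every smooth $1$-form $\eta$. Since $|H(t)|\leq Ce^{-(h+1)|t|}$ and $|\partial_q\Psi|\leq Ce^{h|t|}$, the left hand side is integration against a finite vector valued measure on $Y$. So (\ref{eq:zero}) holds for all bounded Borel $1$-forms.

Let $\Sigma\subseteq\Lambda$ be the countable set of endpoints of chords. For any compact $K\subseteq\RR\times(\Lambda\setminus\Sigma)$ we have $\Psi^{-1}(\Psi(K))=K$. Multiplying $\eta$ by the indicator function of $\Psi(K)$ shows that the integral in (\ref{eq:zero}) vanishes over every such $K$. Therefore $H(t)\,\eta(\partial_q\Psi)$ vanishes almost everywhere, hence everywhere, for each smooth $\eta$. As $\partial_q\Psi\neq0$, this forces $H\equiv0$, a contradiction.
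\end{proof}

\subsection{The linear lower bound}

We begin with two facts about the spectrum of $A$.

\begin{lemma}\label{lem:meromorphic}
The resolvent $(\lambda-A)^{-1}:\cC\to D(A)$ is meromorphic on $\{\re\lambda>0\}$.
\end{lemma}

\begin{proof}
Let $\re\lambda>0$. Suppose $x_k\to0$ weakly in $D(A)$ and $(\lambda-A)x_k\to0$ in $\cC$. Then $\|x_k^\perp\|\to0$ by compactness, and $B(x_k,x_k)\to0$ by (\ref{eq:energy}) and (\ref{eq:bounded}). By (\ref{eq:key}), $\|x_k\|\to0$, and so $\|x_k\|_A\to0$. This shows that $\lambda-A:D(A)\to\cC$ has finite dimensional kernel and closed range. The index of a semi-Fredholm operator is locally constant (\cite[Section IV.5]{Kato}), and $\lambda-A$ is invertible for $\re\lambda>h$. So $\lambda-A$ is Fredholm of index zero on the whole half-plane, and the analytic Fredholm theorem applies.
\end{proof}

Define the {\bf exceptional set}
\[Z:=\{\tau\in\RR\,|\,Ae=i\tau e\text{ for some }e\neq0\text{ with }B(e,e)\geq0\}.\]

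\begin{lemma}\label{lem:exceptional}
The set $Z$ meets every bounded interval in finitely many points. Moreover, let $v\in\cC$ and let $J\subseteq\RR\setminus Z$ be compact. Then there are $C,\sigma_0>0$ such that $x_\lambda:=(\lambda-A)^{-1}v$ satisfies
\[B(x_\lambda,x_\lambda)\leq C\]
whenever $\lambda=\sigma+i\tau$ is not a pole of the resolvent, $\tau\in J$ and $0<\sigma\leq\sigma_0$.
\end{lemma}

\begin{proof}
Choose one eigenvector with $B(e,e)\geq0$ for each $\tau\in Z$. By (\ref{eq:skew}) they are pairwise $B$-orthogonal, so Lemma \ref{lem:schatten} applies to their span. The numbers $(\lambda_0-i\tau)^{-1}$, $\tau\in Z$, are thus eigenvalues of a compact operator. This proves the first claim.

If the second claim fails, there are $\lambda_k\to i\tau$ with $\tau\in J$ and $B(x_{\lambda_k},x_{\lambda_k})\to+\infty$. Since $Ax_\lambda=\lambda x_\lambda-v$, the bound (\ref{eq:bounded}) gives $\|x_{\lambda_k}\|\to\infty$. The vectors $y_k=x_{\lambda_k}/\|x_{\lambda_k}\|$ are bounded in $D(A)$. Pass to a subsequence converging weakly in $D(A)$ to some $e$. Then $Ae=i\tau e$, and $y_k^\perp\to e^\perp$ strongly in $L^2$. Because $B(y_k,y_k)\geq0$, (\ref{eq:key}) gives $1\leq C\|y_k^\perp\|$, so $e\neq0$.

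Now evaluate (\ref{eq:B}) at $(y_k,y_k)$. The first term is weakly upper semicontinuous. The second converges, being the pairing of a weakly and a strongly convergent sequence. Therefore $B(e,e)\geq\limsup B(y_k,y_k)\geq0$, and $\tau\in Z$. This contradicts $\tau\in J$.
\end{proof}

\begin{prop}\label{prop:linear}
We have $\limsup_{T\to\infty}\nu(T)/T>0$.
\end{prop}

\begin{proof}
Suppose $\nu(T)=o(T)$. By Proposition \ref{prop:nonzero} and Corollary \ref{cor:positive}, there is $v=\gamma_g$ with $B(v,v)>0$. Put $b(t):=B(U_tv,v)$, so that $b(0)>0$ and $b(-t)=\overline{b(t)}$. By Proposition \ref{prop:formula}, $b(t)=\int k(t+r)\,d\mu(r)$ for a fixed $k\in C_c^\infty(\RR)$. Hence
\begin{equation}\label{eq:sublinear}
\int_{-T}^T|b(t)|\,dt\leq C\nu(T+C)=o(T).
\end{equation}

For $\re\lambda>h$ we have $B(x_\lambda,v)=\int_0^\infty e^{-\lambda t}b(t)\,dt$. By (\ref{eq:sublinear}) the right hand side is holomorphic on $\{\re\lambda>0\}$. By Lemma \ref{lem:meromorphic}, the identity holds on this half-plane away from the poles. With (\ref{eq:energy}) it gives, for $\lambda=\sigma+i\tau$,
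\begin{equation}\label{eq:poisson}
\int_\RR e^{-\sigma|t|-i\tau t}\,b(t)\,dt=2\sigma B(x_\lambda,x_\lambda).
\end{equation}

We claim that
\begin{equation}\label{eq:negative}
\int_\RR\hat\psi(t)\,b(t)\,dt\leq0\qquad\text{for all }0\leq\psi\in C_c^\infty(\RR).
\end{equation}
Suppose first that $\supp\psi\cap Z=\emptyset$. By Lemma \ref{lem:exceptional} and continuity, the left hand side of (\ref{eq:poisson}) is at most $C\sigma$ for all $\tau\in\supp\psi$ and small $\sigma$. Integrate against $\psi(\tau)$ and let $\sigma\to0$.

For general $\psi$, fix $\chi\in C_c^\infty(\RR)$ with $0\leq\chi\leq1$ and $\chi=1$ near $0$. The set $Z\cap\supp\psi$ is finite, so for small $r>0$ the previous case applies to
\[\psi_r(\tau):=\psi(\tau)\Big(1-\sum_{\tau_0\in Z\cap\supp\psi}\chi\big((\tau-\tau_0)/r\big)\Big).\]
Integration by parts gives $|\hat\psi(t)-\hat\psi_r(t)|\leq Cr(1+r|t|)^{-2}$. By (\ref{eq:sublinear}),
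\[\int_\RR\frac{r\,|b(t)|}{(1+r|t|)^2}\,dt\leq C\sum_{j\geq0}4^{-j}\,r\int_{|t|\leq2^j/r}|b(t)|\,dt\longrightarrow0\qquad\text{as }r\to0.\]
This proves (\ref{eq:negative}).

Finally, take $\psi(\tau)=\chi(\tau/L)$ and let $L\to\infty$. The integral in (\ref{eq:negative}) tends to $2\pi b(0)>0$, a contradiction.
\end{proof}

\subsection{A lower bound at every large scale}

\begin{prop}\label{prop:allscales}
For every $\varepsilon\in(0,1)$, we have $\nu(T)>T^{1-\varepsilon}$ for all sufficiently large $T$.
\end{prop}

\begin{proof}
Abbreviate $B(\gamma_f,\gamma_f)$ by $B[f]$. By Proposition \ref{prop:nonzero} and Corollary \ref{cor:positive}, we can fix $g$ supported in some interval $[0,a]$ with $B[g]=1$. Suppose $T$ is large and $\nu(T)\leq T^{1-\varepsilon}$. Constants below may depend on $g$ and $\varepsilon$, but not on $T$.

Let $m=\lfloor T^{\varepsilon/2}\rfloor$. Choose $t_1,\dots,t_m\in[0,T/4]$ one after another, so that each difference of two of them has distance more than $a$ from $\supp\mu\cup\{0\}$. This is possible, since the earlier points exclude a set of measure at most $2am(2\nu(T)+1)<T/4$. For $\zeta\in\CC^m$ put $g_\zeta=\sum\zeta_i\,g(\cdot-t_i)$. Proposition \ref{prop:formula} gives $B[g_\zeta]=|\zeta|^2$.

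We now smooth these functions many times without losing positivity. Fix $\rho\in C_c^\infty(\RR)$ with $0\leq\hat\rho\leq1$ and $\hat\rho(0)=1$. Let $\kappa=\varepsilon/24$ and $K=T^\kappa$, fix an integer $r\geq4/\kappa$, and define $k\in C_c^\infty(\RR)$ by
\[\hat k(\tau)=1-\big(1-\hat\rho(\tau/K)\big)^r.\]
Then $k$ is supported in $[-C/K,C/K]$, and
\[\|k\|_{L^1}\leq C,\qquad\|k'\|_{L^1}\leq CK,\qquad0\leq1-\hat k(\tau)\leq\min\{1,\,C|\tau|^rK^{-r}\}.\]
Let $N=\lfloor T\rfloor$ and let $g_{\zeta,j}$ be the convolution of $g_\zeta$ with $j$ copies of $k$, for $0\leq j\leq N$. Each $g_{\zeta,j}$ is supported in an interval of length $T$. For any $f$ with such a support, Proposition \ref{prop:formula} and Plancherel's theorem give $B[f]=\int|\hat f|^2M\,d\tau$, where
\[M(\tau)=\frac{-i\tau}{2\pi}\int_{[-T,T]}e^{-i\tau t}\,d\mu(t),\qquad|M(\tau)|\leq|\tau|\,\nu(T).\]
Since $|\hat g_\zeta|^2\leq m|\zeta|^2|\hat g|^2$ and $1-\hat k^{2j}\leq2N(1-\hat k)$, we obtain
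\begin{equation}\label{eq:stable}
B[g_{\zeta,j}]\geq\big(1-C\nu(T)\,mNK^{-r}\big)|\zeta|^2\geq\tfrac12|\zeta|^2.
\end{equation}

So $E_j:=\{\gamma_{g_{\zeta,j}}\,|\,\zeta\in\CC^m\}$ is an $m$-dimensional space on which $B$ is positive. The operator $S=\int k(t)U_t\,dt$ maps $E_{j-1}$ onto $E_j$, and satisfies $\|Sx\|\leq C\|x\|$ and $\|Sx\|_A\leq CK\|x\|$. By (\ref{eq:weyl}) on $E_j$, the $i$-th singular value of $S:E_{j-1}\to E_j$, for the $L^2$ norms, is at most $CKi^{-1/6}$. The product of these singular values is therefore at most
\[(CKm^{-1/6})^m\leq(CT^{-\kappa})^m.\]
This product is the absolute value of a determinant, so it is multiplicative under composition. The map $\zeta\mapsto\gamma_{g_\zeta}$ has norm at most $e^{CT}$. Consequently there is a unit vector $\zeta$ for which $x=\gamma_{g_{\zeta,N}}$ satisfies $\|x\|\leq e^{CT}T^{-\kappa N}$. The bounds on $S$ also give $\|x\|_A\leq e^{CT}$. By (\ref{eq:stable}) and (\ref{eq:bounded}),
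\[\tfrac12\leq B(x,x)\leq e^{CT}T^{-\kappa N},\]
which is false for large $T$.
\end{proof}

Propositions \ref{prop:linear} and \ref{prop:allscales} prove Theorem \ref{thm:signed}, and with it Theorem \ref{thm:main}.

\subsection{Further discussions}

\begin{itemize}
\item {\bf (Comparison with \cite{HT})} A link without chords has $n\equiv0$ and $\mu=0$, so Proposition \ref{prop:nonzero} already contains the three-dimensional chord conjecture. The dimension enters through (\ref{eq:curl}): the plane field $\ker\alpha$ has rank two, so the single equation $\alpha\wedge dx=0$ determines the whole restriction of $dx^\perp$ to it.

\item {\bf (Comparison with \cite{CHR})} A chord in our count may meet $\Lambda$ in its interior, or run several times around a closed orbit. This cannot be avoided in a statement about all contact forms, since every chord in Example \ref{example} lies on one of two closed orbits. If $\Lambda$ meets no closed orbit, then distinct chords have distinct images, and Theorem \ref{thm:main} counts geometrically distinct chords.

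\item {\bf (What is not proved)} The linear bound in Theorem \ref{thm:main} is obtained along a sequence of lengths; for all large lengths we only prove the bound $T^{1-\varepsilon}$. We do not know whether $\liminf n(T)/T$ is always positive. The constants in our estimates also depend on $\Lambda$.
\end{itemize}

\begin{thebibliography}{CHR25}

\bibitem[Arn74]{Hopf}
V.~I. Arnold, \emph{The asymptotic Hopf invariant and its applications} (1974), English translation in Selecta Math. Soviet. \textbf{5} (1986), 327--345.

\bibitem[Arn86]{Arnold}
V.~I. Arnold, \emph{First steps in symplectic topology}, Russian Math. Surveys \textbf{41} (1986), no.~6, 1--21.

\bibitem[AJT05]{AJT}
T.~Ya. Azizov, P.~Jonas and C.~Trunk, \emph{Spectral points of type $\pi_+$ and $\pi_-$ of self-adjoint operators in Krein spaces}, J. Funct. Anal. \textbf{226} (2005), 114--137.

\bibitem[CHR25]{CHR}
V.~Colin, U.~Hryniewicz and A.~Rechtman, \emph{Homoclinic orbits, Reeb chords and nice Birkhoff sections for Reeb flows in 3D}, preprint, 2025.

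\bibitem[DR24]{DR}
N.~V. Dang and G.~Rivi\`ere, \emph{Poincar\'e series and linking of Legendrian knots}, Duke Math. J. \textbf{173} (2024).

\bibitem[DS63]{DS}
N.~Dunford and J.~T. Schwartz, \emph{Linear operators, Part II}, Interscience, 1963.

\bibitem[EN00]{EN}
K.-J. Engel and R.~Nagel, \emph{One-parameter semigroups for linear evolution equations}, Graduate Texts in Mathematics 194, Springer, 2000.

\bibitem[HT]{HT}
M.~Hutchings and C.~H. Taubes, \emph{Proof of the Arnold chord conjecture in three dimensions I}, Math. Res. Lett. \textbf{18} (2011), 295--313; \emph{II}, Geom. Topol. \textbf{17} (2013), 2601--2688.

\bibitem[Kat76]{Kato}
T.~Kato, \emph{Perturbation theory for linear operators}, second edition, Springer, 1976.

\bibitem[Moh01]{Mohnke}
K.~Mohnke, \emph{Holomorphic disks and the chord conjecture}, Ann. of Math. \textbf{154} (2001), 219--222.

\bibitem[She26]{Shelukhin}
E.~Shelukhin, \emph{On orderability and the chord conjecture}, arXiv:2608.10493.

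\end{thebibliography}
\end{document}
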